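\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

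\title[Global deformations without a K\"ahler assumption]{Brieskorn's problem and global deformations of projective bundles without a K\"ahler assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every global deformation of a $\bP^r$-bundle over~$\bP^1$ is a $\bP^r$-bundle over~$\bP^1$ or a $\bP^1$-bundle over~$\bP^r$. No K\"ahler or projectivity assumption is made. This answers a question of Brieskorn from 1965 in every dimension. We also show that every global deformation of~$(\bP^1)^n$ is a tower of $\bP^1$-bundles, and that every global deformation of a rational homogeneous threefold is projective.
\end{abstract}

\maketitle

\section{Introduction}
A \emph{family} is a proper holomorphic submersion $p\colon\sX\to\Delta$ with connected fibers $X_t:=p^{-1}(t)$, where $\Delta\subset\bC$ is a disk around~$0$. The central fiber $X_0$ is called a \emph{global deformation} of the other fibers. Hironaka \cite{Hir62} showed that $X_0$ need not be K\"ahler, even if all the other fibers are projective.

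This possibility is the main obstacle in the classical problem of determining the global deformations of a rational homogeneous manifold. For $b_2=1$, the rigidity theorems of Hwang and Mok (see \cite{Mok16}) assume a K\"ahler family. Without that assumption, rigidity was proved for projective spaces by Siu \cite{Siu89} and for quadrics of dimension $\ge3$ by Hwang \cite{Hwa95}.

For $b_2>1$ rigidity fails, as the Hirzebruch surfaces show, and one asks instead for the structure of~$X_0$. The basic case was raised by Brieskorn \cite{Bri65}:
\begin{question}\label{qu:bri}
What are the global deformations of $\bP^r$-bundles over~$\bP^1$?
\end{question}
Brieskorn settled the case $r=1$, and Nakamura \cite{Nak98} studied the case $r=2$. For arbitrary $r$, Schrack \cite[Thm.~3.4]{Sch16} proved that $X_0$ is a projective bundle over a projective space, provided that $p$ is a projective morphism. His proof uses the relative cone and contraction theorems, and these are not available for general families. In the same article he shows that the flag threefold $\bP(T_{\bP^2})$ has global deformations which are not even almost homogeneous. These examples are still projective, which suggests:
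\begin{question}\label{qu:proj}
Is every global deformation of a rational homogeneous manifold projective?
\end{question}

In this article we answer Question~\ref{qu:bri} for all~$r$. We also answer Question~\ref{qu:proj} for threefolds and for several infinite series. The following statements hold for arbitrary families, the hypotheses being imposed only for $t\neq0$.
\begin{enumerate}[(i)]
\item If $X_t$ is a $\bP^r$-bundle over $\bP^1$, then $X_0$ is a $\bP^r$-bundle over~$\bP^1$ or a $\bP^1$-bundle over~$\bP^r$. The second alternative is needed only if $X_t\cong\bP^1\times\bP^r$ for small $t\ne0$ (Theorem~\ref{thm:bri}).
\item If $X_t\cong\bP^1\times Q^n$ with $n\ge3$, then $X_0$ is a $Q^n$-bundle over~$\bP^1$ or a $\bP^1$-bundle over~$Q^n$ (Theorem~\ref{thm:prod}).
\item If $X_t\cong(\bP^1)^n$, then $X_0$ is a tower of $\bP^1$-bundles (Theorem~\ref{thm:lines}).
\item If $X_t\cong\bP(T_{\bP^2})$, then $X_0$ is a $\bP^1$-bundle over~$\bP^2$ (Theorem~\ref{thm:flag}).
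\end{enumerate}
In each case the bundle structure exists on the whole family near $t=0$, so the family is projective there. For projective families, deformations of $\bP(T_{\bP^n})$ were studied by Peternell and Schrack \cite{PS14}.

Limits of vector fields and of lines are already central to \cite{Siu89} and \cite{Hwa95}. Vector fields with a positive twist appear in the characterizations of projective space by Mori--Sumihiro \cite{MS78} and Wahl \cite{Wah83}. We use such vector fields in place of extremal rays.

After some preliminaries in section~\ref{sec:central}, we prove two general statements. In section~\ref{sec:fields}, an eigenvalue argument restricts the homology class of a limit leaf. In section~\ref{sec:p1}, we show that certain $\bP^1$-bundle structures extend over all of $X_0$ as soon as a single fiber survives. The reason is a characteristic number which measures the degeneration of a fiber and takes the same value on all fibers. Sections~\ref{sec:bri}, \ref{sec:lines} and~\ref{sec:three} contain the applications.

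We write line bundles additively and denote by $\bP(E)$ the bundle of hyperplanes in~$E$. We shrink $\Delta$ whenever convenient, and we put $\Delta^*:=\Delta\setminus\{0\}$.

\section{The central fiber}\label{sec:central}
In all our families, $X_t$ is for $t\neq0$ a rational projective manifold with big anticanonical bundle. We assume this from now on. The two lemmas in this section are standard.

\begin{lem}\label{lem:pic}
The bundle $-K_{X_0}$ is big, so $X_0$ is Moishezon. For every $t\in\Delta$ we have $\Pic\sX\cong H^2(\sX,\bZ)\cong\Pic X_t$.
\end{lem}
\begin{proof}
Bigness follows from semicontinuity. Moishezon manifolds satisfy the Hodge decomposition. Since the Hodge numbers are upper semicontinuous and add up to the Betti numbers, they are constant in the family. So $H^1(\sO)=H^2(\sO)=0$ on every fiber, hence also on~$\sX$. Now use the exponential sequence.
\end{proof}

For a vector bundle $V$ on $\sX$, the sheaf $p_*V$ is free. A basis of it will be called a \emph{basis of sections} of~$V$. Its members stay linearly independent on~$X_0$, because a section vanishing on $X_0$ is divisible by~$t$. After shrinking $\Delta$, they restrict to a basis of $H^0(X_t,V)$ for all $t\ne0$. In particular, a line bundle which is effective on all $X_t$, $t\neq0$, is effective on~$X_0$.

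Recall that a rational curve with normalization $f\colon\bP^1\to X_0$ is \emph{free} if $f^*T_{X_0}$ is nef.

\begin{lem}\label{lem:free}
There is a countable union $R$ of proper closed analytic subsets of~$X_0$ such that every rational curve $C\not\subset R$ is free, satisfies $-K_{X_0}.C>0$, and satisfies $D.C\ge0$ for all effective divisors $D$ on~$X_0$.
\end{lem}
\begin{proof}
Let $\mu\colon X'\to X_0$ be a modification with $X'$ smooth and projective. Rational curves through a very general point of $X'$ are free \cite[II.3.11]{Kol96}. Along such a curve, $T_{X'}\to\mu^*T_{X_0}$ is generically an isomorphism. So its image in $X_0$ is free, and in particular has anticanonical degree at least~$2$. Finally, add to $R$ one divisor from each of the countably many effective classes.
\end{proof}

We call the points outside $R$ \emph{very general}. We tacitly enlarge $R$ by the zero loci of the finitely many nonzero sections and vector fields on $X_0$ under consideration.

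\section{Twisted vector fields}\label{sec:fields}
Let $A\in\Pic\sX$ and let $\theta\in H^0(\sX,T_{\sX/\Delta}(-A))$ be nonzero on~$X_0$. After trivializing $A$ locally, we regard $\theta$ as a vector field with $\theta t=0$. We will use that vector fields lift to normalizations \cite{Sei66} and to minimal resolutions of normal surfaces \cite[\S1]{BW74}.

A \emph{rational leaf} of $\theta$ is a rational curve $C$ which is tangent to $\theta$ and not contained in its zero locus. If $f\colon\bP^1\to C$ is the normalization, then $\theta$ lifts to a nonzero section $\theta_C$ of $T_{\bP^1}(-f^*A)$. Hence
\begin{equation}\label{eq:two}
A.C\le2,
\end{equation}
and $\theta_C$ has $2-A.C$ zeros. By the uniqueness of integral curves, $\theta_C$ vanishes at a point $q$ if and only if $\theta$ vanishes at~$f(q)$.

We call $C$ \emph{regular} if $A.C=2$. Then $\theta$ has no zeros on $C$, so $C$ is smooth. Its normal bundle in $\sX$ is flat, hence trivial. Thus the deformations of $C$ form a $\bP^1$-bundle which fills a neighborhood of $C$ in~$\sX$. They are all regular leaves, since on each of them the normal component of $\theta$ is a section of a sum of copies of $\sO_{\bP^1}(-2)$.

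We say that $\theta$ is \emph{linear} if there is an $M\in\Pic\sX$ such that, for all $t\ne0$, the bundle $M|_{X_t}$ is very ample and the integral curves of $\theta$ in $X_t$ lie on lines of the corresponding embedding.

\begin{lem}\label{lem:surface}
Let $\theta$ be linear and let $\sigma$ be a section of $p$ with $\theta(\sigma(t))\ne0$ for $t\ne0$. Then there are a smooth surface $S$, proper over~$\Delta$, and a morphism $g\colon S\to\sX$ over $\Delta$ with the following properties:
\begin{enumerate}[(i)]
\item For $t\neq0$, $g$ maps $S_t$ isomorphically onto the line through $\sigma(t)$ which is tangent to~$\theta$.
\item $\sigma$ lifts to a section of $S\to\Delta$, and $\theta$ lifts to $\theta_S\in H^0(S,T_S(-g^*A))$.
\end{enumerate}
If $\theta(\sigma(0))\ne0$, then some component of $g(S_0)$ is a rational leaf through~$\sigma(0)$. In particular, there is a rational leaf through every point of $X_0$ where $\theta\neq0$.
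\end{lem}
\begin{proof}
Consider the sections of $M$ which vanish along $\sigma$ together with their derivative in the direction~$\theta$. They form a subbundle of $p_*M$, whose fiber at $t\ne0$ consists of the linear forms vanishing on the line in question. So the closure $\Sigma$ of the union of these lines is an irreducible component of an analytic set. It is a surface which is invariant under~$\theta$. Let $S$ be the minimal resolution of its normalization. Then (i) and (ii) hold.

All components of $S_0$ are rational, since the general fiber of $S\to\Delta$ is~$\bP^1$. The set $g(S_0)=\Sigma\cap X_0$ is invariant under $\theta$ and contains~$\sigma(0)$. This proves the remaining assertions.
\end{proof}

Suppose that $\theta$ is tangent to the fibers of a morphism on $X_t$. In the limit, this morphism may acquire base points, and the leaves of $\theta$ may pass through them. The next proposition rules this out for free leaves on which $A$ is positive.

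\begin{prop}\label{prop:eigen}
Let $N\in\Pic\sX$ and let $u_0,\dotsc,u_m\in H^0(\sX,N)$ be sections without common zeros outside~$X_0$, whose ratios are annihilated by~$\theta$. Let $C\subset X_0$ be a free rational leaf of $\theta$ on which not all $u_i$ vanish identically. If $A.C>0$, then $N.C=0$.
\end{prop}
\begin{proof}
In local trivializations of $A$ and $N$ we have
\begin{equation}\label{eq:lambda}
\theta u_i=\lambda u_i\qquad(i=0,\dotsc,m)
\end{equation}
for a single function~$\lambda$. It is holomorphic outside the common zeros of the~$u_i$. These have codimension $\ge2$ in $\sX$, so $\lambda$ is holomorphic everywhere. By~\eqref{eq:lambda}, a nonzero section $f^*u_i$ can vanish only at zeros of~$\theta_C$.

Assume that $d:=N.C>0$. Then $\theta_C$ has a zero~$q$. Since $A.C>0$, this zero is simple and there is no other. Every nonzero $f^*u_i$ vanishes to order $d$ at~$q$. Put $y:=f(q)$. We can choose the trivialization of $A$ near $y$ and a coordinate $z$ at $q$ such that $\theta_C=z\partial_z$. Then $\lambda(y)=d$. Let $\fm\subset\sO:=\sO_{\sX,y}$ be the maximal ideal.

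We claim that the eigenvalues of $\theta$ on $\fm/\fm^2$ are non-negative integers. Since $\theta t=0$, it is enough to show that the eigenvalues of $[\theta,\cdot\,]$ on $T_yX_0$ are non-positive integers.

Let $\sT\subset f^*T_{X_0}$ be the saturation of $T_{\bP^1}$ and let $\sN$ be the quotient bundle. Locally, the bracket with $\theta$ induces an operator $\nabla$ on $f^*T_{X_0}$ with $\nabla(hv)=\theta_C(h)v+h\nabla v$. It preserves~$\sT$. Near $q$, the bundle $\sT$ is generated by $z^{-w_0}f^*\theta$ for some $w_0\ge1$, so $\nabla$ acts on its fiber at $q$ by~$-w_0$.

The operator induced on $\sN$ is multiplied by $f^*h$ when $\theta$ is replaced by~$h\theta$. It therefore defines a connection on $\sN$ (the Bott connection), whose only singularity is a logarithmic pole at~$q$. As $\bP^1\setminus\{q\}$ is simply connected, $\sN$ is trivialized there by its space $V$ of flat sections. These sections are meromorphic at~$q$. So the stalk $\sN_q$ is a lattice in $V\otimes\bC\{z\}[z^{-1}]$ which is stable under $z\partial_z$. Such a lattice is generated by homogeneous elements. Hence it has a basis $z^{-w_j}e_j$, where the $e_j$ form a basis of $V$ and $w_j\in\bZ$. It follows that
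\[
\sN\cong\bigoplus_j\sO_{\bP^1}(w_j)
\]
and that $\nabla$ acts on the fiber of $\sN$ at $q$ with eigenvalues~$-w_j$. Since $C$ is free, all $w_j$ are non-negative. This proves the claim.

Consequently, the eigenvalues of $\theta$ on $\sO/\fm^k$ are non-negative integers for every~$k$, and those of $\theta+\lambda$ are at least~$d$. Let $I:=(u_0,\dotsc,u_m)\subset\sO$. By~\eqref{eq:lambda}, the surjection
\[
(\sO/\fm^k)^{\oplus(m+1)}\longrightarrow(I+\fm^k)/\fm^k,\qquad(h_i)\longmapsto\sum h_iu_i
\]
intertwines $\theta+\lambda$ with~$\theta$. So $\theta$ is injective on $(I+\fm^k)/\fm^k$.

On the other hand, the common zeros of the $u_i$ lie in $X_0$, so $t^e\in I$ for some $e$ by the Nullstellensatz. For $k>e$, the class of $t^e$ is nonzero and is annihilated by~$\theta$. This is a contradiction.
\end{proof}

\section{Limits of $\bP^1$-bundles}\label{sec:p1}
In this section, $X_t$ is isomorphic to a fixed rational homogeneous manifold $X$ for $t\ne0$. By \cite{FG65}, the family is a holomorphic fiber bundle over~$\Delta^*$. Its monodromy on $H^*(X,\bZ)$ is trivial. The group $\Aut X/\Aut^0X$ consists of diagram automorphisms and acts faithfully on the Schubert classes. So the structure group reduces to $\Aut^0X$, and the bundle is trivial by Grauert's Oka principle. We fix an isomorphism
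\begin{equation}\label{eq:triv}
\sX\setminus X_0\cong X\times\Delta^*
\end{equation}
and use it to identify $\Pic\sX$ with $\Pic X$.

Let $\pi\colon X\to Y$ be a $\bP^1$-bundle with fiber class~$\ell$, and let $A:=T_{X/Y}$. Restricting to the fibers of $\pi$, we see that $h^0(T_X(-A))=1$. So a basis of sections of $T_{\sX/\Delta}(-A)$ consists of one element~$\theta$, which we call the \emph{vector field of~$\pi$}. Outside $X_0$ it has no zeros, and its leaves are the fibers of~$\pi$. These are lines in the minimal embedding of~$X$, so $\theta$ is linear.

We will assume that
\begin{equation}\label{eq:quad}
A^2+cH^2=0\ \text{ in }H^4(X,\bQ)\quad\text{for some $H\in\pi^*\Pic Y$ and $c\in\bQ_{\ge0}$.}
\end{equation}
This holds with $c=0$ for $X=\bP^1\times Y$. It also holds for the flag threefold, as we will see in section~\ref{sec:three}.

\begin{prop}\label{prop:bundle}
Assume \eqref{eq:quad}, and assume that $\theta$ has a regular leaf in~$X_0$. Then there is a family $\sY\to\Delta$ with $Y_t\cong Y$ for $t\neq0$ and a $\bP^1$-bundle $\sX\to\sY$ over $\Delta$ which extends~$\pi$.
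\end{prop}
\begin{proof}
We show that every point of $X_0$ lies on a regular leaf.

Glue $\sX$ and $X\times(\bP^1\setminus\{0\})$ by means of~\eqref{eq:triv}. This gives a compact manifold $\overline\sX$ which is a differentiable fiber bundle over~$\bP^1$. Extend $A$ to $\overline\sX$ by gluing it to $T_{X/Y}$ via~$\theta$. Since $X$ has no odd cohomology, the Leray--Hirsch theorem applies. So the class of $H$ extends to $\overline\sX$, and \eqref{eq:quad} yields
\begin{equation}\label{eq:kappa}
A^2+cH^2=\kappa.[X_0]\qquad\text{for some }\kappa\in H^2(\overline\sX,\bQ).
\end{equation}

Now let $x\in X_0$ be arbitrary. Choose a section $\sigma$ through $x$ over a small disk, and let $g\colon S\to\sX$ be as in Lemma~\ref{lem:surface}. Away from $t=0$, the surface $S$ is the pullback of $\pi$ along $t\mapsto\pi(\sigma(t))$. As $Y$ is simply connected, we can extend this map differentiably from a small punctured disk to $\bP^1\setminus\{0\}$. This completes $S$ to a closed oriented $4$-manifold $\overline S$ with a map $g\colon\overline S\to\overline\sX$ over~$\bP^1$. By~\eqref{eq:kappa},
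\begin{equation}\label{eq:const}
(g^*A)^2+c\,(g^*H)^2=\kappa.\ell.
\end{equation}
The right-hand side does not depend on~$x$.

We compute the left-hand side. The lift of $\sigma$ meets a unique component $\Gamma$ of~$S_0$. This component has multiplicity one, and $x\in g(\Gamma)$. If $S_0$ is reducible, then $K_S.S_0=-2$ shows that it contains a $(-1)$-curve other than~$\Gamma$. Contracting such curves successively, we obtain a map $\rho\colon\overline S\to P$ onto a sphere bundle over $\bP^1$. It is holomorphic near $t=0$ and contracts exactly the components of $S_0$ other than~$\Gamma$. These components span the orthogonal complement of $\rho^*H^2(P,\bQ)$, which is negative definite. The class $\tau$ of the vertical tangent bundle of $P$ has degree $2$ on the fibers and satisfies $\tau^2=0$.

The class $g^*H$ has degree zero on the general fiber of~$\overline S$. It is therefore a combination of $[S_0]$ and of contracted components, so
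\begin{equation}\label{eq:H}
(g^*H)^2\le0.
\end{equation}
Outside $S_0$, the vector field $\theta_S$ and our extension of $A$ identify $g^*A$ with the vertical tangent bundle of~$P$. This identification is meromorphic along~$S_0$. Its order $a$ along $\Gamma$ is non-negative, because $\theta_S$ is holomorphic and $\rho$ is an isomorphism at the general point of~$\Gamma$. Hence
\[
g^*A=\rho^*\tau-a[S_0]-[D],
\]
where $D$ is a divisor supported on the contracted components. This gives
\begin{equation}\label{eq:A}
(g^*A)^2=-4a+D^2\le0.
\end{equation}

If $x$ lies on the given regular leaf, then $S_0$ is irreducible and $a=0$. In this case equality holds in \eqref{eq:H} and \eqref{eq:A}, so $\kappa.\ell=0$. For arbitrary $x$, it now follows from \eqref{eq:const}, \eqref{eq:H} and \eqref{eq:A} that $a=0$ and $D=0$.

Thus $g^*A.\Gamma=2$, so $g|_\Gamma$ is not constant. Moreover, $\theta_S$ restricts to a nonzero section of $T_\Gamma(-g^*A)\cong\sO_\Gamma$, which has no zeros. By the uniqueness of integral curves, $\theta$ has no zeros on $g(\Gamma)$. So $g(\Gamma)$ is a regular leaf through~$x$.

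We have shown that all leaves of $\theta$ in $\sX$ are regular. Each of them has arbitrarily small neighborhoods which are $\bP^1$-bundles of leaves. The space of leaves is therefore a complex manifold $\sY$, and $\sX\to\sY$ is a $\bP^1$-bundle. Since $p$ is a proper submersion, so is $\sY\to\Delta$.
\end{proof}

\begin{rem}
Some hypothesis like \eqref{eq:quad} is necessary. The $\bP^1$-bundle $\bP(\Omega^1_{\bP^3})\to Q^4$ can be deformed to a morphism from a Fano manifold onto a quadric cone, with fiber $\bP^3$ over the vertex and fiber $\bP^1$ elsewhere (cf.~\cite{WW16}).
\end{rem}

\section{Projective bundles over $\bP^1$}\label{sec:bri}
We need two more lemmas. The first one extends a morphism to $\bP^1$ over the central fiber, and the second one shows that the extension has no special fibers.

\begin{lem}\label{lem:pencil}
Assume that $\Pic\sX\cong\bZ^2$. Let $F\in\Pic\sX$ be a primitive class such that $F|_{X_t}$ is globally generated with $h^0=2$ for $t\ne0$. Suppose that $F.C=0$ for some rational curve $C$ through a very general point of~$X_0$. Then $F$ defines a morphism $\Phi\colon\sX\to\bP^1\times\Delta$, all of whose fibers have codimension~$2$.
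\end{lem}
\begin{proof}
Since $-K_{X_0}.C>0$, the classes of degree zero on $C$ are exactly the integer multiples of~$F$. Let $\sum m_iD_i$ be an effective divisor of class $F$ on~$X_0$, with $D_i$ prime. By Lemma~\ref{lem:free}, all $D_i$ have degree zero on $C$, so $D_i\sim n_iF$. A nonzero effective divisor is not linearly equivalent to zero, so $n_i>0$. From $\sum m_in_i=1$ we see that the divisor is prime.

A basis of sections $u_0,u_1$ of $F$ therefore defines two distinct prime divisors on~$X_0$. So the common zeros of $u_0$ and $u_1$ have codimension $\ge3$ in~$\sX$. A set of this codimension which is defined by two equations is empty. The fibers of the resulting morphism are divisors in the~$X_t$.
\end{proof}

\begin{lem}\label{lem:purity}
Let $Y$ be rational homogeneous. Let $\Phi\colon\sW\to B$ be a proper morphism from a complex manifold onto a smooth surface, all of whose fibers have dimension $\dim Y$. If $\Phi$ is a $Y$-bundle outside a discrete subset of~$B$, then it is a $Y$-bundle.
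\end{lem}
\begin{proof}
We may assume that $B$ is a ball and that $\Phi$ is a bundle over $B^*:=B\setminus\{0\}$. The sheaf $\Phi_*\ker(d\Phi)$ is reflexive, because $\Phi^{-1}(0)$ has codimension~$2$. So it is a locally free sheaf of Lie algebras. Over $B^*$ its fiber is the semisimple algebra $\fg:=H^0(T_Y)$. The Killing form is nondegenerate over $B^*$, hence over~$B$. After shrinking $B$, the sheaf is therefore isomorphic to $\fg\otimes\sO_B$. Since $\Phi$ is proper, the simply connected group $G$ with Lie algebra $\fg$ acts on $\sW$ over~$B$. The fibers over $B^*$ are orbits $G/P$, for a fixed parabolic subgroup~$P$.

Let $T\subset P$ be a maximal torus. The $P$-fixed points over $B^*$ form a section of~$\Phi$. Its closure $Z$ is a connected component of the fixed locus of~$T$, hence a smooth surface. The $T$-weights on $T_z\sW$ do not depend on $z\in Z$, so the nonzero ones are the weights of $\fg/\fp$.

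The stabilizer $P_z$ of any $z\in Z$ contains $P$, and these weights are invariant under the Weyl group of the Levi factor of~$P_z$. If $P_z\ne P$, then $\fg/\fp$ would have two opposite weights, which is impossible. So $P_z=P$, and $T_z\sW=\fg/\fp\oplus T_zZ$.

It follows that the natural map $G/P\times Z\to\sW$ is a local isomorphism. It is proper, and bijective over~$B^*$, so it is an isomorphism. By the assumption on the fiber dimension, the modification $Z\to B$ is finite. Hence $Z\cong B$.
\end{proof}

We first treat products. By the theorems of Siu \cite{Siu89} and Hwang \cite{Hwa95}, the next result applies to $Y=\bP^r$ and to $Y=Q^n$, $n\ge3$.

\begin{thm}\label{thm:prod}
Let $Y$ be a rational homogeneous manifold with $b_2(Y)=1$, all of whose global deformations are isomorphic to~$Y$. Let $\sX\to\Delta$ be a family with $X_t\cong\bP^1\times Y$ for $t\ne0$. Then, after shrinking $\Delta$, either $\sX$ is a $Y$-bundle over $\bP^1\times\Delta$, or $\sX\cong\bP(\sE)$ for a rank-$2$ bundle $\sE$ on $Y\times\Delta$.
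\end{thm}
\begin{proof}
Let $F$ be the pullback of $\sO_{\bP^1}(1)$ and let $\theta$ be the vector field of the projection to~$Y$, so that $A=2F$. Let $C$ be the rational leaf through a very general point of~$X_0$. By \eqref{eq:two} and Lemma~\ref{lem:free}, we have $F.C\in\{0,1\}$.

If $F.C=1$, then $C$ is regular, and Proposition~\ref{prop:bundle} gives a $\bP^1$-bundle $\Psi\colon\sX\to\sY$. By hypothesis $Y_0\cong Y$, so $\sY\cong Y\times\Delta$ by \cite{FG65}. We take $\sE:=\Psi_*F$.

If $F.C=0$, then Lemma~\ref{lem:pencil} gives $\Phi\colon\sX\to\bP^1\times\Delta$. It is a submersion outside the fibers over finitely many points of $\bP^1\times\{0\}$. Every other fiber over $\bP^1\times\{0\}$ is a global deformation of $Y$, hence isomorphic to~$Y$. We conclude by \cite{FG65} and Lemma~\ref{lem:purity}.
\end{proof}

We can now answer Question~\ref{qu:bri}. We omit the classical case $r=1$.

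\begin{thm}\label{thm:bri}
Let $r\ge2$ and let $\sX\to\Delta$ be any family such that $X_t$ is a $\bP^r$-bundle over~$\bP^1$ for all $t\ne0$. After shrinking $\Delta$, one of the following holds:
\begin{enumerate}[(i)]
\item $\sX\cong\bP(\sE)$ over $\Delta$, where $\sE$ is a vector bundle of rank $r+1$ on $\bP^1\times\Delta$.
\item $X_t\cong\bP^1\times\bP^r$ for $t\ne0$, and $\sX\cong\bP(\sE)$ over $\Delta$, where $\sE$ is a vector bundle of rank $2$ on $\bP^r\times\Delta$.
\end{enumerate}
In particular, $X_0$ is projective.
\end{thm}
\begin{proof}
Since $r\ge2$, the class $F$ of a fiber of $X_t\to\bP^1$ is the unique primitive class with $F^2=0$ and $F.(-K_{X_t})^r>0$. So $F\in\Pic\sX$ does not depend on~$t$. Choose $H\in\Pic\sX$ which restricts to $\sO_{\bP^r}(1)$ on these fibers, and write $(X_t,H)=(\bP(E_t),\sO(1))$.

The generic splitting type of $E_t$ is characterized by finitely many of the numbers $h^0(X_t,H+kF)$, and each of them jumps only on a discrete subset of~$\Delta$. After shrinking $\Delta$ and twisting $H$, we may thus assume that
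\[
E_t\cong E:=\sO_{\bP^1}\oplus\sO_{\bP^1}(a_1)\oplus\dotsb\oplus\sO_{\bP^1}(a_r),\qquad0\le a_1\le\dotsb\le a_r,
\]
for all $t\ne0$. If $a_r=0$, we apply Theorem~\ref{thm:prod}. So let $a_r\ge1$. Then $H-F$ is effective on every fiber.

Let $u_0,u_1$ be a basis of sections of $F$, and let $\sT\subset T_{\sX/\Delta}$ be the kernel of the twisted form $u_0\,du_1-u_1\,du_0$. This is a saturated subsheaf, and it restricts to $T_{X_t/\bP^1}$ for $t\neq0$. By the relative Euler sequence,
\[
H^0(X_t,T_{X_t/\bP^1}(-H))\cong H^0(\bP^1,E^*)\ne0.
\]
Let $\theta$ be a member of a basis of the free sheaf $p_*\sT(-H)$. As $\sT$ is saturated, $\theta$ is nonzero on every fiber of~$p$. For $t\neq0$, it restricts on each $\bP^r$ to a section of $T_{\bP^r}(-1)$, whose integral curves lie on the lines through one point. So $\theta$ is linear, with $A=H$ and $M=H+F$.

Let $C$ be the rational leaf of $\theta$ through a very general point of~$X_0$. If $F.C>0$, then $H.C\ge F.C>0$ by Lemma~\ref{lem:free}. This contradicts Proposition~\ref{prop:eigen}, applied with $N=F$. So $F.C=0$.

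Lemma~\ref{lem:pencil} now gives a morphism $\Phi\colon\sX\to\bP^1\times\Delta$. As in the previous proof, Siu's theorem and Lemma~\ref{lem:purity} show that $\Phi$ is a $\bP^r$-bundle. Hence $\sX\cong\bP(\Phi_*H)$.
\end{proof}

Two compact complex manifolds are \emph{deformation equivalent} if they can be joined by a chain of families.

\begin{cor}
Let $E$ be a vector bundle of rank $r+1\ge3$ on $\bP^1$ whose degree is not divisible by $r+1$. Then every compact complex manifold which is deformation equivalent to $\bP(E)$ is a $\bP^r$-bundle over~$\bP^1$.
\end{cor}
\begin{proof}
The hypothesis says that $K+2F$ is not divisible by $r+1$ in $H^2(\bP(E),\bZ)$. This condition is invariant under deformation. So it is enough to consider one family with a fiber $X_{t_0}\cong\bP(E)$.

The fibers near $X_{t_0}$ are $\bP^r$-bundles over $\bP^1$ by \cite{Kod63}. By semicontinuity, $-K$ is then big on all fibers, and the proof of Lemma~\ref{lem:pic} applies. Twist $E$ so that $H=\sO(1)$ is very ample, and extend $F$ and $H$ to~$\sX$. Their sections on $X_{t_0}$ extend, since the higher cohomology vanishes there. So for $t$ outside a discrete set, $H$ embeds $X_t$ and $F$ defines a submersion $X_t\to\bP^1$. The fibers of this submersion have degree $H^r.F=1$, so they are linear spaces. At the remaining points we apply Theorem~\ref{thm:bri}, where case~(ii) is excluded by the hypothesis.
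\end{proof}

\begin{rem}
For $r=2$, case (ii) of Theorem~\ref{thm:bri} occurs with nontrivial central bundles $\sE|_{\bP^2\times\{0\}}$, by Str{\o}mme's construction \cite{Str83}. For $r\ge3$, it is a question of Koll\'ar and Peskine whether the trivial rank-$2$ bundle on $\bP^r$ has a nontrivial locally free specialization. We do not address that question here.
\end{rem}

\section{Products of projective lines}\label{sec:lines}
Let $X_t\cong(\bP^1)^n$ for $t\ne0$, and fix a trivialization~\eqref{eq:triv}. We denote by $F_1,\dotsc,F_n$ the pullbacks of $\sO_{\bP^1}(1)$ and by $\ell_1,\dotsc,\ell_n$ the dual basis of curve classes. Let $\theta_j\in H^0(T_{\sX/\Delta}(-2F_j))$ be the vector field of the projection with fiber class~$\ell_j$.

The common zeros of a basis of sections $u_0,u_1$ of $F_i$ form a proper subset of~$X_0$. This set is empty or of pure codimension $2$ in~$\sX$. The cycle $B_i$ defined by $u_0=u_1=0$ is therefore an effective divisor on~$X_0$, possibly zero.

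\begin{lem}\label{lem:base}
Let $i\ne j$, and let $g\colon S\to\sX$ be any surface associated with $\theta_j$ by Lemma~\ref{lem:surface}. Then $B_i.\ell_j\le0$. If equality holds, then $g^*F_i$ has degree zero on every component of~$S_0$.
\end{lem}
\begin{proof}
The ratio $(g^*u_0:g^*u_1)$ is constant on $S_t$ for $t\ne0$, and it depends meromorphically on $t\in\Delta$. After a change of basis over a smaller disk, we may thus assume that $g^*u_1=0$. Then $g^*u_0$ defines a divisor $V$ of class $g^*F_i$ which is supported on~$S_0$.

Let $e\in H^4_c(\sX,\bZ)$ be the Euler class of $F_i\oplus F_i$, localized by the section $(u_0,u_1)$. It is Poincar\'e dual to the cycle $B_i$, so it is the product of $[X_0]\in H^2_c(\sX,\bZ)$ with the class of $B_i$ in $H^2(X_0,\bZ)=H^2(\sX,\bZ)$. Hence $\int_Sg^*e=B_i.\ell_j$.

On the other hand, $g^*e$ is the Euler class localized by $(g^*u_0,0)$, so $\int_Sg^*e=g^*F_i.V=V^2$. By Zariski's lemma, $V^2\le0$, with equality only if $V$ is a rational multiple of~$S_0$.
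\end{proof}

\begin{thm}\label{thm:lines}
Let $\sX\to\Delta$ be any family with $X_t\cong(\bP^1)^n$ for $t\ne0$. After shrinking $\Delta$, there is a tower of $\bP^1$-bundles
\[
\sX=\sX_n\longrightarrow\sX_{n-1}\longrightarrow\dotsb\longrightarrow\sX_1\longrightarrow\Delta.
\]
In particular, $X_0$ is projective.
\end{thm}
\begin{proof}
A rational curve $C$ through a very general point of $X_0$ has class $\sum c_j\ell_j$ with $c_j=F_j.C\ge0$. Its \emph{support} $\{j\mid c_j>0\}$ is not empty, by Lemma~\ref{lem:free}. Such curves exist by Lemma~\ref{lem:surface}. We choose one whose support $J$ is minimal.

For $i\notin J$ we have
\[
0\le B_i.C=\sum_{j\in J}c_j\,B_i.\ell_j.
\]
By Lemma~\ref{lem:base}, this forces $B_i.\ell_j=0$ for all $i\notin J$ and $j\in J$.

Now fix $j\in J$, and let $C_j$ be the rational leaf of $\theta_j$ through a very general point. It is the image of a component of $S_0$, for a surface $S$ as in Lemma~\ref{lem:surface}. Lemma~\ref{lem:base} gives $F_i.C_j=0$ for all $i\notin J$. By minimality, the support of $C_j$ equals $J$, so it contains~$j$. Thus $2F_j.C_j\ge2$, which means that $C_j$ is regular.

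By Proposition~\ref{prop:bundle}, $\sX$ is a $\bP^1$-bundle over a family whose fibers for $t\neq 0$ are isomorphic to $(\bP^1)^{n-1}$. We conclude by induction on~$n$.
\end{proof}

\section{The threefold case}\label{sec:three}
The rational homogeneous threefolds are $\bP^3$, $Q^3$, $\bP^1\times\bP^2$, $(\bP^1)^3$ and the flag threefold $X=\bP(T_{\bP^2})\subset\bP^2\times\bP^2$. Only the last one remains to be considered.

Let $L_1,L_2$ be the two hyperplane classes on~$X$. The projection defined by $L_2$ has relative tangent bundle $A_1=2L_1-L_2$, and the projection defined by $L_1$ has relative tangent bundle $A_2=2L_2-L_1$. We have
\[
-K_X=2(A_1+A_2),\qquad A_1^2+3L_2^2=A_2^2+3L_1^2=4(L_1^2-L_1L_2+L_2^2)=0.
\]
So both projections satisfy~\eqref{eq:quad}.

\begin{thm}\label{thm:flag}
Let $\sX\to\Delta$ be any family with $X_t\cong\bP(T_{\bP^2})$ for $t\ne0$. After shrinking $\Delta$, we have $\sX\cong\bP(\sE)$ for a rank-$2$ bundle $\sE$ on $\bP^2\times\Delta$.
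\end{thm}
\begin{proof}
Let $\theta_i\in H^0(T_{\sX/\Delta}(-A_i))$, $i=1,2$, be the vector fields of the two projections. We claim that, for some $i$, there is a rational leaf $C$ of $\theta_i$ through a very general point of $X_0$ with $A_i.C>0$.

Suppose first that $\theta_1\wedge\theta_2=0$ on~$X_0$. Then both fields have the same leaf $C$ through a very general point. Since $(A_1+A_2).C>0$, the claim holds.

So assume that $\theta_1\wedge\theta_2\ne0$ on~$X_0$. The expression $\theta_1\wedge\theta_2\wedge[\theta_1,\theta_2]$ is a well-defined section of $-K_{X_0}-2A_1-2A_2$, which is the trivial bundle. If this section is nonzero, then $\theta_1$ has no zeros. All its rational leaves are then regular, and the claim holds.

In the remaining case, $\theta_1$ and $\theta_2$ generate a foliation of rank $2$ on~$X_0$. The leaves of $\theta_2$ are algebraic, so on a dense Zariski open set they are the fibers of a smooth morphism to a surface. Let $C_1$ be the leaf of $\theta_1$ through a very general point $x$ of this set. The leaves of $\theta_2$ through the general points of $C_1$ sweep out an irreducible surface, whose closure we call~$\Lambda$. It contains the local integral surface of the foliation through~$x$. Hence it is invariant under $\theta_1$ and~$\theta_2$.

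Both fields lift to the minimal resolution $\Lambda'$ of the normalization of~$\Lambda$. This is a smooth Moishezon surface, hence projective, and it is covered by rational curves. If $\Lambda'\cong\bP^2$, then one of the $A_i$ is ample on $\Lambda'$, because $(A_1+A_2).C_1>0$. The leaf of $\theta_i$ through $x$ then has the required property.

Otherwise, $\Lambda'$ has a fibration whose general fiber $\Gamma$ is~$\bP^1$. We can choose $\Gamma$ such that its image contains a very general point of~$X_0$. Then $A_i.\Gamma>0$ for some~$i$. Since the normal bundle of $\Gamma$ is trivial, $\theta_i$ is tangent to~$\Gamma$. So the image of $\Gamma$ is the required leaf. This proves the claim.

By symmetry we may assume $i=1$. Proposition~\ref{prop:eigen}, applied to a basis of sections of $N=L_2$, gives $L_2.C=0$. So $A_1.C=2L_1.C$ is positive and even, and $C$ is regular. By Proposition~\ref{prop:bundle} there is a $\bP^1$-bundle $\Psi\colon\sX\to\sY$ with $Y_t\cong\bP^2$ for $t\ne0$. Then $Y_0\cong\bP^2$ as well, so $\sY\cong\bP^2\times\Delta$ and $\sX\cong\bP(\Psi_*L_1)$.
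\end{proof}

Thus the families considered in \cite[Thm.~5.5]{Sch16} account for all global deformations of the flag threefold. Combining Theorems~\ref{thm:bri}, \ref{thm:lines} and~\ref{thm:flag} with \cite{Siu89} and \cite{Hwa95}, we obtain:

\begin{cor}
Every global deformation of a rational homogeneous threefold is projective. It is either $Q^3$ or a tower of projective bundles over a point.
\end{cor}

\begin{rem}
Proposition~\ref{prop:bundle} relies on the negativity of the intersection form on the fibers of a surface, and we do not know a substitute for fibers of higher dimension. In particular, our arguments do not answer Question~\ref{qu:proj} for $\bP^a\times\bP^b$ with $a,b\ge2$.
\end{rem}

\end{document}
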